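\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

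\begin{document}

\title[Generic singular sets of harmonic maps]{Non-isolated singularities of harmonic maps with generic boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a generic regularity theorem for harmonic maps to round spheres that holds in every dimension and allows non-isolated singularities. It applies to subcritical maps, those whose energy density satisfies a Hardy inequality with constant less than one at small scales. For such a map from an $n$-dimensional domain to the $k$-sphere with generic smooth boundary data, the singular points with a unique tangent map form a set of Hausdorff dimension at most $n-k-1$, the dimension that topology can force. There are no such points when $n\le k$, and otherwise almost all of them are modeled on the radial projection.

These results follow from a weighted index principle. Generically, a tangent map occurs only in codimension at least the sum of the blow-up rates of its Jacobi fields, and this sum is at least $k+1$ however singular the link may be.

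We also prove a conjecture of X. Li: for every $n\ge3$, a stationary harmonic map from $\R^n$ to the $(n-1)$-sphere with the radial projection as a blow-down is a translate of the radial projection.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected smooth domain, and let $k\ge2$. A map $u\in H^1(\Omega,\Sp^k)$ is \textbf{weakly harmonic} if
\begin{equation}\label{eq:hm}
\Delta u+|\nabla u|^2u=0 .
\end{equation}
Some singularities of such maps are forced by topology. Let $\Omega$ be a tubular neighborhood of a round $(n-k-1)$-sphere, or a ball if $n=k+1$, and let the boundary map have degree one on the boundary of each normal disc. Then the singular set of an energy minimizer meets every normal disc and has dimension at least $n-k-1$.

Other singularities have no such explanation. The equator map $(x',y)\mapsto(x'/|x'|,0)$ on $\R^7\times\R^{n-7}$ is minimizing in $\Sp^k$ for every $k\ge7$ \cite{JK,SU3}, and its singular set has dimension $n-7$ however large $k$ is. This leads to the following question.
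\begin{quote}
\emph{For generic boundary data, does the singular set have dimension at most $n-k-1$?}
\end{quote}
X. Li \cite{LiGeneric} recently gave a positive answer for stable stationary maps in the first dimension in which singularities occur, where they are isolated. We are not aware of any generic improvement of the dimension of a non-isolated singular set for harmonic maps. In this paper we obtain the bound $n-k-1$ for all $n$ and $k$, under a strict stability condition and at the points where the tangent map is unique.

\subsection{Main results for sphere targets}

\begin{defn}
A weakly harmonic map $u\in H^1(\Omega,\Sp^k)$ is \textbf{subcritical} if there are $\theta\in(0,1)$ and $\Lambda\ge0$ such that
\begin{equation}\label{eq:hardy}
\int_\Omega|\nabla u|^2f^2\le\theta\int_\Omega|\nabla f|^2+\Lambda\int_\Omega f^2\qquad\text{for all }f\in H^1_0(\Omega).
\end{equation}
\end{defn}

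Because $\Lambda$ is arbitrary, this is a condition on small scales near the singular set. It is a strict form of stability. If $k\ge3$ and the second variation is bounded below by $\epsilon\int|\nabla u|^2|X|^2$ with $\epsilon\ge0$, then averaging over target directions as in \cite{SU3} gives \eqref{eq:hardy} with $\theta=k/(k-2+\epsilon k)$. Thus a margin $\epsilon>2/k$ is enough.

The equator map of $\R^m$, $m\ge7$, and its products with Euclidean factors satisfy \eqref{eq:hardy} with $\theta=4(m-1)/(m-2)^2$. For an example with a compact singular set, let $F:\R^{16}\to\R^9$ be the quadratic octonionic Hopf map, which is a harmonic morphism \cite{BW}, and let $e$ be a unit vector. Then $(F-e)/|F-e|$ is singular along a $7$-sphere, and the positive supersolution $|F-e|^{-7/2}$ gives \eqref{eq:hardy} with $\theta=32/49$.

Let $h$ be a tangent map of a subcritical map at a singular point. The degrees of its homogeneous Jacobi fields of locally finite energy form a sequence $\gamma_1\le\gamma_2\le\cdots\to\infty$; see Lemma \ref{lem:cone}. We call them the \textbf{exponents} of $h$. Let $\sing_*u$ be the set of singular points of $u$ at which all tangent maps have the same negative exponents, with multiplicity. It contains every singular point at which the tangent map is unique, or unique up to isometries of the domain and target. A set of boundary maps is \textbf{generic} if its complement is meager in the $C^\infty$ topology.

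\begin{thm}\label{thm:main}
There is a generic set $\Phi\subset C^\infty(\p\Omega,\Sp^k)$ such that every subcritical harmonic map $u$ with $u|_{\p\Omega}\in\Phi$ has the following properties.
\begin{enumerate}
\item If $n\le k$, then $\sing_*u$ is empty.
\item If $n\ge k+1$, then $\dim_\Hau\sing_*u\le n-k-1$. At $\Hau^{n-k-1}$-almost every point of $\sing_*u$, every tangent map has the form
\begin{equation}\label{eq:radial}
h(x)=\frac{Lx}{|Lx|},\qquad L:\R^n\to\R^{k+1}\text{ linear},\quad LL^T=\mathrm{Id}.
\end{equation}
\end{enumerate}
\end{thm}

Nothing is assumed about the structure of the singular set or about the singularities of the tangent maps. Jacobi fields need not be integrable, and no classification of tangent maps is used.

\begin{rmk}
Theorem \ref{thm:main} falls short of a full answer to the question above in two ways. First, it does not cover minimizers that fail to be subcritical. Second, we do not prove that $\sing_*u=\sing u$. This equality would follow from the uniqueness of tangent maps, which L. Simon \cite{Simon} proved for smooth links and which is open in general.
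\end{rmk}

The first restriction disappears in a classical Dirichlet problem. Following A. Baldes \cite{Baldes} and F. H\'elein \cite{Helein}, consider the ellipsoid $N_b=\{(y,z)\in\R^{k+1}\times\R:|y|^2+z^2/b^2=1\}$, with boundary data in its equator $\Sp^k$.

\begin{cor}\label{cor:ellipsoid}
Let $0<b<1$. An energy minimizer in $H^1(\Omega,N_b)$ with boundary value in $\Phi$ either is smooth, or takes values in $\Sp^k$ and satisfies (1) and (2) of Theorem \ref{thm:main}.
\end{cor}

\subsection{A weighted index principle for tangent maps}

For isolated singularities, the quantity that governs genericity is the Morse index of the link \cite{LiGeneric}. In higher dimensions we count each unstable direction with its rate. Define the \textbf{total instability} of $h$ by
\[
\kappa(h)=\sum_{\gamma_j<0}|\gamma_j|.
\]
For $x\in\sing_*u$, let $\kappa_u(x)$ be the common value of $\kappa$ on the tangent maps at $x$.

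\begin{thm}\label{thm:principle}
There is a generic set $\Phi\subset C^\infty(\p\Omega,\Sp^k)$ such that, for every subcritical harmonic map $u$ with $u|_{\p\Omega}\in\Phi$ and every $a>0$, the set
\[
\{x\in\sing_*u:\kappa_u(x)\ge a\}
\]
has Hausdorff dimension at most $n-a$ if $a\le n$, and is empty if $a>n$.
\end{thm}

If $h$ depends on exactly $m$ variables, then translations contribute $m$ to $\kappa(h)$. This part of $\kappa$ reproduces the bound $n-m$ of Federer's dimension reduction, and the rest is the gain from genericity. The next theorem shows that the total always reaches the topological codimension. By a \textbf{subcritical cone} we mean a non-constant $0$-homogeneous weakly harmonic map in $H^1_{\rm loc}(\R^n,\Sp^k)$ that satisfies \eqref{eq:hardy} on every ball with $\Lambda=0$ and a fixed $\theta<1$.

\begin{thm}\label{thm:kappa}
Every subcritical cone $h:\R^n\to\Sp^k$ satisfies $\kappa(h)\ge k+1$. Equality can hold only for the maps \eqref{eq:radial}.
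\end{thm}

\subsection{Rigidity at infinity}

X. Li \cite{LiGeneric} deduced from generic regularity that, for $3\le n\le7$, an entire energy minimizer with a radial blow-down is radial. It is conjectured there that both the dimension bound and the minimizing hypothesis can be dropped. We confirm this, with no stability or subcriticality assumption.

\begin{thm}\label{thm:rigidity}
Let $n\ge3$ and let $u\in H^1_{\rm loc}(\R^n,\Sp^{n-1})$ be a stationary harmonic map. Suppose that $u(R_j\,\cdot)\to x/|x|$ in $H^1_{\rm loc}$ for some $R_j\to\infty$. Then $u(x)=(x-x_0)/|x-x_0|$ for some $x_0\in\R^n$.
\end{thm}

\subsection{Proof strategy}

The argument of \cite{LiGeneric} compares two maps after matching their singular points. For non-isolated singular sets no such matching is available, and there is no maximum principle to order the solutions. We use three other ingredients.

\begin{itemize}
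\item The difference of two sphere-valued harmonic maps satisfies an exact energy identity. Under \eqref{eq:hardy} this gives an $H^1$ estimate across both singular sets, whatever their relative position.

\item Near a cone, passing from scale $r$ to scale $r/2$ acts on differences almost as a compact self-adjoint operator. This operator multiplies volume in its unstable directions by $2^{\kappa}$. Hence, in a suitable finite-dimensional family, the solutions that stay near the cone for $N$ scales around a given center have measure about $2^{-N\kappa}$ at most. Summing over $2^{Nn}$ centers gives the dimension $n-\kappa$. A Runge theorem shows that boundary perturbations reach all the unstable directions.

\item To bound $\kappa$, we test the Jacobi form of the link with the $k+1$ conformal fields of the target, multiplied by a power of $|\nabla h|$. Jensen's inequality gives $\kappa\ge k$. The last unit comes from the translation fields, which these test fields cannot fully capture.
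\end{itemize}

Theorem \ref{thm:rigidity} is proved separately. Conservation laws force fast decay at infinity, and F. Lin's null Lagrangian \cite{Lin87} then calibrates the map.

\subsection{History and related results}

The partial regularity theory of minimizers is due to R. Schoen and K. Uhlenbeck \cite{SU1,SU2}. For sphere targets it was refined in \cite{SU3,Okayasu,LinWang}, and X. Li \cite{LiOptimal} obtained the optimal bound $n-\min\{k+1,7\}$ for $k\ge3$. The scalar operator $\Delta+|\nabla u|^2$ that appears in \eqref{eq:hardy} is central to the work of M. Karpukhin and D. Stern \cite{KS}. Perturbations of singular harmonic maps were studied in \cite{HardtLin,McIntoshSimon,HardtMou,GL}.

The closest earlier result is \cite{LiGeneric}. It builds on the Sard--Smale theory for isolated singularities of minimal submanifolds of Y. Li and Z. Wang \cite{LiWang} and of A. Carlotto, Y. Li and Z. Wang \cite{CLW}. From these papers we take the idea of embedding a set of singular solutions in a finite-dimensional space of Jacobi fields. For area-minimizing hypersurfaces \cite{HardtSimon,CMS,CMSW} and the obstacle problem \cite{FRS}, generic regularity is proved with monotone one-parameter families. Our replacement for monotonicity, an invariant cone together with a volume estimate, is modeled on hyperbolic dynamics \cite{BR}. The duality proof of the Runge property goes back to P. Lax \cite{Lax}.

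The translation eigenfields of a smooth link were found by Y. L. Xin \cite{Xin} and A. El Soufi \cite{ElSoufi}. Further index bounds for smooth links into spheres are in \cite{Nakajima,LiOptimal}. The averaging over conformal fields and the refined Kato inequality in Section \ref{s:kappa} come from \cite{SU3,Okayasu,LinWang}. For the difficulties of spectral theory on general singular links, see \cite{GGZ}. Theorem \ref{thm:rigidity} is an analogue of the theorem of L. Simon and B. Solomon \cite{SS}, and its decay step follows the scheme for integrable cones in \cite{AS}.

\subsection{Organization of the paper}

Section \ref{s:prelim} contains the estimate for differences and the linear theory. Theorem \ref{thm:kappa} is proved in Section \ref{s:kappa}, and the Sard theorem in Section \ref{s:sard}. Section \ref{s:proofs} deduces the generic statements. Section \ref{s:rigidity} proves Theorem \ref{thm:rigidity}.

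\section{Preliminaries}\label{s:prelim}

We write $V_u=|\nabla u|^2$ and $u_{x,r}=u(x+r\,\cdot)$, and we use the same rescaling notation for vector fields.

\subsection{Subcritical maps}

Let $\cS(\theta,\Lambda)$ be the set of weakly harmonic maps $\Omega\to\Sp^k$ with smooth boundary values that satisfy \eqref{eq:hardy} and $\int V_u\le\Lambda$. Let $\cK(\theta)$ be the set of weakly harmonic maps in $H^1_{\rm loc}(B_2,\Sp^k)$ that satisfy \eqref{eq:hardy} on $B_2$ with $\Lambda=0$. Put $\theta'=(1+\theta)/2$.

By the Poincar\'e inequality, there is $r_0=r_0(n,\theta,\Lambda)>0$ such that each $u\in\cS(\theta,\Lambda)$ satisfies \eqref{eq:hardy} on every set $\Omega\cap B_{2r_0}(x)$ with constants $(\theta',0)$. In particular, $u_{x,r}\in\cK(\theta')$ if $r\le r_0$ and $B_{2r}(x)\subset\Omega$.

If $v$ is sphere-valued and $v-u\in H^1_0$, then testing \eqref{eq:hm} with $v-u$ gives the familiar identity (cf. \cite{JK})
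\[
\int|\nabla v|^2-\int|\nabla u|^2=\int|\nabla(v-u)|^2-V_u|v-u|^2 .
\]
So $u\in\cS(\theta,\Lambda)$ minimizes energy on each $\Omega\cap B_{2r_0}(x)$. By \cite{SU1,SU2}, it is smooth near $\p\Omega$, its singular set is closed and has dimension at most $n-3$, and its tangent maps at singular points are non-constant and $0$-homogeneous. These tangent maps are subcritical cones. Subcritical cones are minimizing by the same identity, so their singular sets also have codimension at least three.

\begin{lem}\label{lem:difference}
Let $u,v$ be weakly harmonic on an open set, both satisfying \eqref{eq:hardy} there, and let $w=u-v$. For every compactly supported Lipschitz function $\zeta$,
\begin{equation}\label{eq:cacc}
(1-\theta)\int|\nabla(\zeta w)|^2\le\int(|\nabla\zeta|^2+\Lambda\zeta^2)|w|^2 .
\end{equation}
If $u,v\in\cS(\theta,\Lambda)$, then
\begin{equation}\label{eq:global}
\|w\|_{H^1(\Omega)}\le C(\Omega,\theta,\Lambda)\big(\|w\|_{L^2(\Omega)}+\|w\|_{C^1(\p\Omega)}\big).
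\end{equation}
\end{lem}

\begin{proof}
Put $\bar V=(V_u+V_v)/2$. Subtracting the two equations gives
\begin{equation}\label{eq:diff}
-\Delta w=\bar Vw+\tfrac12\langle\nabla w,\nabla(u+v)\rangle(u+v),\qquad w\cdot(u+v)=0 .
\end{equation}
Test with the bounded function $\zeta^2w$. The last term drops out, and
\[
\int|\nabla(\zeta w)|^2-\bar V\zeta^2|w|^2=\int|\nabla\zeta|^2|w|^2 .
\]
Since $\bar V$ satisfies \eqref{eq:hardy}, we obtain \eqref{eq:cacc}.

Next let $g$ extend $w|_{\p\Omega}$ with $\|g\|_{C^1(\bar\Omega)}\le C\|w\|_{C^1(\p\Omega)}$, and test with $\tilde w=w-g$:
\[
\int|\nabla\tilde w|^2-\bar V|\tilde w|^2=\int\bar Vg\cdot\tilde w-\langle\nabla g,\nabla\tilde w\rangle-\tfrac12\langle\nabla w,\nabla(u+v)\rangle\,(u+v)\cdot g .
\]
By \eqref{eq:hardy} and the energy bound, the right side is at most $C\|g\|_{C^1}(\|\tilde w\|_{H^1}+\|g\|_{C^1})$. This gives \eqref{eq:global}.
\end{proof}

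Inequality \eqref{eq:hardy} bounds the energy locally. Hence $\cK(\theta)$ is compact in $L^2(B_2)$, and by \eqref{eq:cacc} convergence in it is strong in $H^1_{\rm loc}$. Likewise, a sequence in $\cS(\theta,\Lambda)$ whose boundary values converge smoothly has a subsequence that converges in $H^1(\Omega)$ to an element of $\cS(\theta,\Lambda)$.

\subsection{Jacobi fields}

A field $X$ with values in $\R^{k+1}$ is \textbf{tangent} to $u$ if $X\cdot u=0$ almost everywhere. Set
\[
Q_u(X,Y)=\int\langle\nabla X,\nabla Y\rangle-V_u\,X\cdot Y .
\]
A \textbf{Jacobi field} of $u$ on an open set $D$ is a tangent field $X\in H^1_{\rm loc}(D)$ such that $Q_u(X,Y)=0$ for all tangent $Y\in H^1$ with compact support in $D$. Both conditions are imposed across the singular set. Testing with $\zeta^2X$ shows that Jacobi fields also satisfy \eqref{eq:cacc}.

\begin{lem}\label{lem:limit}
Let $u_i,v_i$ be weakly harmonic on $D$, satisfy \eqref{eq:hardy} there with fixed constants, and converge to $u$ in $L^2_{\rm loc}$. Suppose that either $X_i$ is a Jacobi field of $u_i$ for all $i$, or $X_i=(u_i-v_i)/\delta_i$ with $\delta_i>0$. If $X_i$ is bounded in $L^2_{\rm loc}$, then a subsequence converges to a Jacobi field of $u$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$.
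\end{lem}

\begin{proof}
By \eqref{eq:cacc}, $u_i$ and $v_i$ converge strongly in $H^1_{\rm loc}$, and a subsequence of $X_i$ converges to some $X$ as stated. We may assume that all three sequences converge almost everywhere. Then $X$ is tangent to $u$.

Let $W_i=V_{u_i}$ in the first case and $W_i=(V_{u_i}+V_{v_i})/2$ in the second. Then $W_i^{1/2}\to V_u^{1/2}$ in $L^2_{\rm loc}$. The sequence $W_i^{1/2}X_i$ is bounded in $L^2_{\rm loc}$ by \eqref{eq:hardy}, so it converges weakly to $V_u^{1/2}X$.

Let $Y\in H^1$ be bounded, compactly supported and tangent to $u$. In the first case, test with $Y-(Y\cdot u_i)u_i$, which is uniformly bounded and tends to $Y$ in $H^1$. In the second case, test \eqref{eq:diff} with $Y/\delta_i$, and note that $((u_i+v_i)\cdot Y)\nabla(u_i+v_i)\to0$ in $L^2$. In both cases we obtain $Q_u(X,Y)=0$. An unbounded $Y$ is the $H^1$ limit of its truncations $Y\min\{1,M/|Y|\}$.
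\end{proof}

\subsection{The spectrum of a subcritical cone}

For a subcritical cone $h$, let $q_h(X)=\int_{\Sp^{n-1}}|\nabla X|^2-V_h|X|^2$, defined on the fields in $H^1(\Sp^{n-1})$ that are tangent to $h$.

\begin{lem}\label{lem:cone}
The space of $L^2$ tangent fields on $\Sp^{n-1}$ has an orthonormal basis of eigenfields $X_j$ of $q_h$, with eigenvalues $-(n-2)^2/4<\lambda_1\le\lambda_2\le\cdots\to\infty$. Put
\[
\gamma_j=\gamma(\lambda_j),\qquad\gamma(\lambda)=-\frac{n-2}2+\sqrt{\frac{(n-2)^2}4+\lambda}.
\]
Each $r^{\gamma_j}X_j(\omega)$ is a Jacobi field on $\R^n$. Every Jacobi field on a ball centered at the origin has the form $\sum_jc_jr^{\gamma_j}X_j(\omega)$.
\end{lem}

\begin{proof}
Apply \eqref{eq:hardy} to a product $\zeta(r)f(\omega)$ and optimize over $\zeta$. The sharp radial Hardy inequality gives
\begin{equation}\label{eq:link}
\int_{\Sp^{n-1}}V_hf^2\le\theta\int_{\Sp^{n-1}}|\nabla f|^2+\frac{(n-2)^2}4f^2 .
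\end{equation}
Hence $q_h+\frac{(n-2)^2}4\|\cdot\|_{L^2}^2$ is equivalent to the square of the $H^1$ norm. The domain of $q_h$ contains the tangential projections of all smooth fields, so it is dense. The first assertion now follows from Rellich's theorem.

Since $\gamma_j>-(n-2)/2$, the field $r^{\gamma_j}X_j$ is in $H^1_{\rm loc}(\R^n)$. It is a Jacobi field away from the origin by separation of variables, and a cutoff argument extends this across the origin. Conversely, let $X$ be a Jacobi field. Testing with $\zeta(r)X_j$ shows that $\langle X(r\,\cdot),X_j\rangle_{L^2}$ is a linear combination of $r^{\gamma_j}$ and $r^{2-n-\gamma_j}$. The second term is absent because $|X|/r\in L^2_{\rm loc}$.
\end{proof}

\section{The total instability of a tangent map}\label{s:kappa}

In this section we prove Theorem \ref{thm:kappa}. After a rotation, write $h(x',y)=h_0(x')$, where $x'\in\R^m$ and $h_0$ has no direction of translation invariance. Then $m\ge3$, because $h_0$ is non-constant, homogeneous and in $H^1_{\rm loc}$. Test functions that vary slowly in $y$ show that $h_0$ is a subcritical cone. A Jacobi field of $h_0$, extended independently of $y$, is a Jacobi field of $h$. So $\kappa(h)\ge\kappa(h_0)$, and we may assume that $h=h_0$ is defined on $\R^m$.

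Apply Lemma \ref{lem:limit} to difference quotients of $h$. It shows that $\p_1h,\dots,\p_mh$ belong to $H^1_{\rm loc}$ and are Jacobi fields. They are linearly independent and homogeneous of degree $-1$. By Lemma \ref{lem:cone}, it follows that $m\ge5$, and that their restrictions to the sphere span an $m$-dimensional space $T$ of eigenfields with eigenvalue $3-m$. In particular $\kappa(h)\ge m$, which proves the theorem if $m\ge k+2$.

From now on $m\le k+1$. All integrals are over $\Sp^{m-1}$, and $V=V_h$. Let $h^*g$ be the pullback of the round metric. Put
\[
D=|h^*g|^2-\frac{V^2}{m-1}\ge0,\qquad p=\frac{m-3}{m-2}.
\]

\begin{lem}\label{lem:bochner}
The function $f=V^{p/2}$ belongs to $H^1(\Sp^{m-1})$, and
\[
\int|\nabla f|^2-\frac{m-3}{m-1}\int Vf^2+p\int_{\{V>0\}}\frac DVf^2\le-(m-3)\int f^2 .
\]
\end{lem}

\begin{proof}
On the regular part of the link, the Bochner formula reads
\[
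\tfrac12\Delta V=|\nabla dh|^2+(m-2)V-\frac{m-2}{m-1}V^2+D .
\]
Let $\psi=(V+\epsilon)^{1/2}$. Each component of $\nabla dh$ is a trace-free symmetric form in $m-1$ variables, which gives the refined Kato inequality $|\nabla dh|^2\ge\frac{m-1}{m-2}|\nabla\psi|^2$. Since $p-1=-1/(m-2)$, the gradient terms cancel when we compute the Laplacian of $f_\epsilon=\psi^p$. We obtain
\begin{equation}\label{eq:sub}
\Delta f_\epsilon\ge\frac{f_\epsilon}{V+\epsilon}\Big((m-3)V-\frac{m-3}{m-1}V^2+pD\Big).
\end{equation}
We know that $|\nabla h|\in H^1$, so $f_\epsilon\in H^1$. The singular set of the link has codimension at least three, hence zero capacity. Thus $f_\epsilon$ is an $H^1$ limit of non-negative test functions supported in the regular set. The right side of \eqref{eq:sub} is bounded in absolute value by $C(1+V)f_\epsilon$, so by \eqref{eq:link} we may test \eqref{eq:sub} with $f_\epsilon$. Finally, $(1+V)f_1^2\in L^1$, and we let $\epsilon\to0$ by dominated convergence and lower semicontinuity.
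\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
Multiply $f$ by a constant so that $\int f^2=1$. For an orthonormal basis $e_1,\dots,e_{k+1}$ of $\R^{k+1}$, let
\[
Y_\alpha=f\,\big(e_\alpha-(e_\alpha\cdot h)h\big).
\]
These tangent fields are in $H^1$ by \eqref{eq:link}. They satisfy $\sum|Y_\alpha|^2=kf^2$ and $\sum|\nabla Y_\alpha|^2=k|\nabla f|^2+2Vf^2$. Since $m\le k+1$, we have $\frac{k-2}k\ge\frac{m-3}{m-1}$. Lemma \ref{lem:bochner} therefore gives
\begin{equation}\label{eq:mean}
\bar\lambda:=\frac1k\sum_\alpha q_h(Y_\alpha)=\int|\nabla f|^2-\frac{k-2}k\int Vf^2\le3-m .
\end{equation}

Define the weights
\[
\beta_j=\sum_\alpha\langle Y_\alpha,X_j\rangle_{L^2}^2=\Big|\int fX_j\Big|^2\in[0,1].
\]
By Parseval's identity, $\sum\beta_j=k$ and $\sum\beta_j\lambda_j=k\bar\lambda$. The function $G(\lambda)=\max\{-\gamma(\lambda),0\}$ is convex and non-increasing, and $G(3-m)=1$. By Jensen's inequality,
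\begin{equation}\label{eq:jensen}
\sum_j\beta_jG(\lambda_j)\ge kG(\bar\lambda)\ge k .
\end{equation}

Choose an orthonormal basis $T_1,\dots,T_m$ of $T$ for which the vectors $M_i=\int fT_i$ are mutually orthogonal, and include it in the eigenbasis $\{X_j\}$. Let $P_\omega$ be the orthogonal projection onto the image of $dh(\omega)$. It has rank at most $m-1$, and $T_i(\omega)=P_\omega T_i(\omega)$. If $M_i\ne0$ and $o_i=M_i/|M_i|$, then
\[
|M_i|^2=\Big(\int f\,P_\omega o_i\cdot T_i\Big)^2\le\int f^2|P_\omega o_i|^2 .
\]
The $o_i$ are orthonormal, so $\sum_i|M_i|^2\le m-1$. Together with \eqref{eq:jensen}, this gives
\[
\kappa(h)=\sum_j\beta_jG(\lambda_j)+\sum_j(1-\beta_j)G(\lambda_j)\ge k+\sum_{i=1}^m(1-|M_i|^2)\ge k+1 .
\]

Suppose that $\kappa(h)=k+1$. Then equality holds in \eqref{eq:mean}, so $m=k+1$ and $D=0$. Thus $h^*g=\frac V{m-1}g$. The stress-energy tensor $\frac12Vg-h^*g$ is divergence free and $m-1>2$, so $V$ is constant on the regular set, which is connected. The link is therefore Lipschitz, hence smooth. It is a local homothety between unit spheres of the same dimension, so it is an isometry.
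\end{proof}

\section{Meagerness of large singular sets}\label{s:sard}

Fix $\theta$ and $\Lambda$, and write $\cS=\cS(\theta,\Lambda)$ and $\cK=\cK(\theta')$. In this section $\|\cdot\|$ is the norm of $H=L^2(B_1,\R^{k+1})$. A \emph{cone} is a subcritical cone whose restriction to $B_2$ belongs to $\cK$.

\subsection{Linearization of the change of scale}

Define $S:H\to H$ by $Sw=w(\cdot/2)$. This bounded operator fixes every cone. For a cone $h$, the fields $r^{\gamma_j}X_j$ are mutually orthogonal in $H$. By Lemmas \ref{lem:limit} and \ref{lem:cone}, their closed span is the space of square integrable Jacobi fields of $h$ on $B_1$. Let $\Pi_h$ be the orthogonal projection onto this space, and set
\[
A_h=S\Pi_h .
\]
Then $A_h$ is compact and self-adjoint, and its non-zero eigenvalues are the numbers $2^{-\gamma_j}$. Let $E_h$ be the span of the fields with $\gamma_j<0$, let $\pi_h$ be the orthogonal projection onto $E_h$, and let $\pi_h^\perp=1-\pi_h$. Then
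\begin{equation}\label{eq:det}
\det(A_h|_{E_h})=2^{\kappa(h)},\qquad\|A_h\pi_h^\perp\|\le1 .
\end{equation}

\begin{lem}\label{lem:step}
Let $h$ be a cone.
\begin{enumerate}
\item Let $u_i\in\cK$ tend to $h$ in $L^2(B_2)$, and let $Y$ be a homogeneous Jacobi field of $h$. Then there are Jacobi fields $Y_i$ of $u_i$ on $B_{3/2}$ with $\|Y_i-Y\|\to0$.
\item If cones $h_i$ tend to $h$, then $A_{h_i}\to A_h$ in operator norm.
\item If $u_i,v_i\in\cK$ tend to $h$ in $H$ and $w_i=u_i-v_i$, then $\|Sw_i-A_hw_i\|=o(\|w_i\|)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:hardy}, the tangent fields $Y-(Y\cdot u_i)u_i$ are bounded in $H^1(B_{7/4})$. They converge weakly to $Y$. The forms $Q_{u_i}$ are uniformly coercive on $H^1_0(B_{3/2})$. So there is a Jacobi field $Y_i$ of $u_i$ on $B_{3/2}$ with the same trace as $Y-(Y\cdot u_i)u_i$, and the $Y_i$ are bounded in $H^1(B_{3/2})$. By Lemma \ref{lem:limit}, every weak limit is a Jacobi field of $h$ with the same trace as $Y$. By coercivity it equals $Y$.

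(2) Let $f_i\rightharpoonup f$ in $H$. By Lemma \ref{lem:limit}, a subsequence of $\Pi_{h_i}f_i$ converges to a Jacobi field $X$ of $h$, weakly in $H$ and strongly in $L^2(B_{1/2})$. For $Y$ and $Y_i$ as in (1), with $u_i=h_i$, we have
\[
\langle X,Y\rangle=\lim\langle\Pi_{h_i}f_i,Y_i\rangle=\lim\langle f_i,Y_i\rangle=\langle f,Y\rangle .
\]
Hence $X=\Pi_hf$, and $A_{h_i}f_i\to A_hf$ strongly. Since $A_h$ is compact, this implies convergence in norm.

(3) We may assume that $w_i\ne0$. By Lemma \ref{lem:limit}, a subsequence of $w_i/\|w_i\|$ converges to a Jacobi field $X$ of $h$, weakly in $H$ and strongly in $L^2(B_{1/2})$. Then both $Sw_i/\|w_i\|$ and $A_hw_i/\|w_i\|$ converge strongly to $SX$.
\end{proof}

\subsection{The volume estimate}

Call a set $\cT$ of cones \textbf{admissible} if it is non-empty and compact, and all its elements have the same negative exponents. Let $I$ be the number of these exponents, and let $\kappa$ be the common total instability. Let $\sigma>0$ be such that the eigenvalues of $A_h$ on $E_h$ are at least $1+3\sigma$. Because of this gap and Lemma \ref{lem:step}(2), the map $h\mapsto\pi_h$ is uniformly continuous on $\cT$ in operator norm.

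\begin{prop}\label{prop:volume}
Let $\cT$ be admissible and $\epsilon>0$. There are $\eta_0,C>0$ with the following properties.
\begin{enumerate}
\item Let $u\in\cK$ and $h\in\cT$ satisfy $\|u-h\|_{L^2(B_2)}\le\eta_0$. Then there is an $I$-dimensional space of Jacobi fields of $u$ on $B_{3/2}$ whose non-zero elements satisfy $\|\pi_h^\perp Y\|<\frac12\|\pi_hY\|$.
\item Let $h_0\in\cT$, $N\in\mathbb N$ and $\cU\subset\cK$. Suppose that all $u,v\in\cU$ satisfy
\[
\|u-h_0\|\le\eta_0,\qquad\max_{0\le j\le N}\dist_H(S^ju,\cT)\le\eta_0,\qquad\|\pi_{h_0}^\perp(u-v)\|\le\|\pi_{h_0}(u-v)\| .
\]
Then $\Hau^I(\pi_{h_0}\cU)\le C\,2^{-N(\kappa-\epsilon)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from the compactness of $\cT$ and Lemma \ref{lem:step}(1), applied to a homogeneous basis of $E_h$.

We prove (2). Below, $C$ and the implied constants depend only on $\cT$. Let $\alpha>0$ be small in terms of $\cT$ and $\epsilon$. By Lemma \ref{lem:step} and compactness, there is $\eta_1>0$ such that
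\begin{equation}\label{eq:step}
\|Sw-A_hw\|\le\alpha\|w\|
\end{equation}
whenever $h\in\cT$ and $w$ is the difference of two maps in $\cK$ within distance $\eta_1$ of $h$. We will take $\eta_0$ much smaller than $\eta_1$.

Fix $u_*\in\cU$. For $1\le j\le N$, choose $h_j\in\cT$ within distance $\eta_0$ of $S^ju_*$, and write $A_j,E_j,\pi_j$ for the objects attached to $h_j$. Since $Sh_j=h_j$, we have $\|h_{j+1}-h_j\|\le C\eta_0$. So we may assume that $\|\pi_{j+1}-\pi_j\|\le\alpha$. By \eqref{eq:det}, the linear map $L_j=\pi_{j+1}A_j:E_j\to E_{j+1}$ satisfies
\begin{equation}\label{eq:L}
\|L_j\xi\|\ge(1+2\sigma)\|\xi\|,\qquad|\det L_j|\ge(1-\alpha)^I2^\kappa .
\end{equation}

We claim that, for $0\le j\le N$, the set $S^j\cU$ lies within distance $\eta_1$ of $h_j$, and every difference $w$ of two of its elements satisfies $\|\pi_j^\perp w\|\le\|\pi_jw\|$. This holds for $j=0$. Suppose that it holds for some $j<N$. Then \eqref{eq:step} and \eqref{eq:det} give
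\begin{equation}\label{eq:iterate}
\pi_{j+1}Sw=L_j\pi_jw+O(\alpha\|\pi_jw\|),\qquad\|\pi_{j+1}^\perp Sw\|\le(1+C\alpha)\|\pi_jw\| .
\end{equation}
For small $\alpha$ it follows that
\[
\|\pi_{j+1}Sw\|\ge(1+\sigma)\|\pi_jw\|\ge\|\pi_{j+1}^\perp Sw\|,
\]
which is the second part of the claim for $j+1$.

The two maps whose difference is $w$ lie within distance $\eta_0$ of fixed points of $S$. So $\|Sw-w\|\le C\eta_0$, and
\[
(1+\sigma)\|\pi_jw\|\le\|\pi_{j+1}w\|+C\eta_0\le(1+2\alpha)\|\pi_jw\|+C\eta_0 .
\]
Hence $\|w\|+\|Sw\|\le C\eta_0$, with $C$ independent of $j$. Taking $S^ju_*$ as one of the two maps proves the first part of the claim for $j+1$, if $\eta_0$ is small.

By \eqref{eq:L} and \eqref{eq:iterate}, we have $\|\pi_jw\|\le(1+C\alpha)\|L_j^{-1}\pi_{j+1}Sw\|$. Thus $\pi_jS^j\cU$ is the image of $L_j^{-1}\pi_{j+1}S^{j+1}\cU$ under a $(1+C\alpha)$-Lipschitz map. For small $\alpha$, it follows that
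\[
\Hau^I(\pi_jS^j\cU)\le2^{-(\kappa-\epsilon)}\,\Hau^I(\pi_{j+1}S^{j+1}\cU).
\]
Iterate this inequality, and use that $\pi_NS^N\cU$ has diameter at most $2\eta_1$.
\end{proof}

\subsection{Runge approximation}

Let $u\in\cS$, and let $K_u$ be the space of Jacobi fields of $u$ in $H^1_0(\Omega)$. By \eqref{eq:hardy}, the form $Q_u+\Lambda\|\cdot\|_{L^2}^2$ is coercive on the tangent fields in $H^1_0(\Omega)$. So $K_u$ is finite-dimensional and the Fredholm alternative holds.

On the regular set, a Jacobi field is smooth and solves
\[
\Delta X+V_uX+2\langle\nabla u,\nabla X\rangle u=0 .
\]
It is smooth up to $\p\Omega$ if its boundary value is smooth. By \cite{Aronszajn}, a solution on a connected open set vanishes identically if it vanishes on an open subset, or has zero Cauchy data on an open piece of $\p\Omega$. Removing $\sing u$ does not disconnect any connected open set. Consequently $Z\mapsto\p_\nu Z$ is injective on $K_u$.

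Let $\psi$ be a smooth tangent field on $\p\Omega$, and extend it to a smooth tangent field $\tilde\psi$ supported near $\p\Omega$. For $Z\in K_u$ we have $Q_u(\tilde\psi,Z)=\int_{\p\Omega}\psi\cdot\p_\nu Z$. The Fredholm alternative therefore shows that
\begin{equation}\label{eq:solvable}
\psi\text{ is the boundary value of a Jacobi field in }H^1(\Omega)\iff\psi\perp\p_\nu K_u .
\end{equation}

\begin{lem}\label{lem:runge}
Let $B'\Subset B\Subset\Omega$ be balls. Every Jacobi field $Y$ of $u$ on $B$ is a limit in $L^2(B')$ of Jacobi fields in $H^1(\Omega)$ with smooth boundary values.
\end{lem}

\begin{proof}
Let $f\in L^2(B',\R^{k+1})$ be orthogonal to all Jacobi fields in $H^1(\Omega)$ with smooth boundary values. It suffices to show that $f\perp Y$. Since $f\perp K_u$, there is a tangent field $Z\in H^1_0(\Omega)$ with $Q_u(Z,\cdot)=\langle f,\cdot\rangle_{L^2}$ on the tangent fields in $H^1_0(\Omega)$.

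Let $X$ be a Jacobi field with smooth boundary value $\psi$, and choose $\tilde\psi$ to vanish on $B$. Then
\[
0=\langle f,X-\tilde\psi\rangle_{L^2}=Q_u(Z,X-\tilde\psi)=-\int_{\p\Omega}\psi\cdot\p_\nu Z .
\]
By \eqref{eq:solvable}, $\p_\nu Z\in\p_\nu K_u$. After subtracting an element of $K_u$, we may assume that $\p_\nu Z=0$. Unique continuation then gives $Z=0$ on $\Omega\setminus\overline{B'}$. Let $\zeta\in C_c^\infty(B)$ equal $1$ near $\overline{B'}$. Then $\langle f,Y\rangle_{L^2}=Q_u(Z,\zeta Y)=Q_u(Y,Z)=0$.
\end{proof}

\subsection{The Sard theorem}

Fix an admissible family $\cT$ and a number $s\ge0$ with $s>n-\kappa$. Let $\eta_0$ be given by Proposition \ref{prop:volume} with $\epsilon=(s-n+\kappa)/2$. Choose $\eta=\eta(\cT,s,\theta)\in(0,\min\{1,\eta_0/3\})$ so that
\begin{equation}\label{eq:shift}
h\in\cT,\quad\|u-h\|_{L^2(B_2)}\le\eta,\quad|y|\le\eta\quad\Longrightarrow\quad\|u(\cdot+y)-h\|\le\eta_0 .
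\end{equation}
Fix $r\in(0,r_0]$. For $u\in\cS$, define the compact set
\[
\Sigma(u)=\big\{x\in\Omega:\dist(x,\p\Omega)\ge3r,\ \dist_{L^2(B_2)}(u_{x,\tau},\cT)\le\eta\text{ for all }0<\tau\le r\big\}.
\]
If $u_i\to u$ in $L^2$, then $\Sigma(u_i)$ eventually lies in any given neighborhood of $\Sigma(u)$. Hence the Hausdorff content $\Hau^s_\infty(\Sigma(u))$ is upper semicontinuous in $u$. By convention, $\Hau^0_\infty$ equals $1$ on non-empty sets.

\begin{thm}\label{thm:sard}
Let $c>0$ and $\cB=\{u\in\cS:\Hau^s_\infty(\Sigma(u))\ge c\}$. The boundary values of the maps in $\cB$ form a meager subset of $C^\infty(\p\Omega,\Sp^k)$.
\end{thm}

\begin{proof}
Fix $u_0\in\cB$, with boundary value $\varphi_0$. For $\rho>0$, let $\mathcal F_\rho$ be the set of boundary values $\varphi$ of those $u\in\cB$ for which $\|u-u_0\|_{L^2(\Omega)}\le\rho$ and $\|\varphi-\varphi_0\|_{C^1}\le\rho$. This set is closed, by the compactness in Section \ref{s:prelim} and upper semicontinuity. Since $L^2\times C^1$ is separable, it suffices to show that $\mathcal F_\rho$ has empty interior for some $\rho>0$.

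\medskip
\emph{Step 1: choice of the perturbations.} For $x\in\Sigma(u_0)$, choose $h_x\in\cT$ within $L^2(B_2)$ distance $\eta$ of $(u_0)_{x,r}$. By Proposition \ref{prop:volume}(1) and Lemma \ref{lem:runge}, there is an $I$-dimensional space $\cX_x$ of Jacobi fields of $u_0$ on $\Omega$, with smooth boundary values, such that
\begin{equation}\label{eq:rich}
\|\pi_{h_x}^\perp X_{z,r}\|<\tfrac12\|\pi_{h_x}X_{z,r}\|\qquad\text{for all }X\in\cX_x\setminus\{0\}
\end{equation}
when $z=x$. By continuity, \eqref{eq:rich} holds for all $z$ in a closed ball $U_x$ centered at $x$. We take its radius less than $r$, and so small that $\|(u_0)_{z,r}-h_x\|\le2\eta$ for $z\in U_x$.

Choose finitely many points $x_l$ such that the concentric open balls of half the radius cover $\Sigma(u_0)$. If $\rho$ is small and $\|u-u_0\|_{L^2}\le\rho$, then these balls also cover $\Sigma(u)$, and $\|u_{z,r}-h_{x_l}\|\le\eta_0$ for $z\in U_{x_l}$.

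Let $\Psi$ be the span of $\p_\nu K_{u_0}$ and the boundary values of the spaces $\cX_{x_l}$. It is a finite-dimensional space of smooth fields tangent to $\varphi_0$, and we fix a Euclidean norm $|\cdot|$ on it. Let $\cX$ be the space of all Jacobi fields of $u_0$ in $H^1(\Omega)$ with boundary value in $\Psi$. The trace map $\cX\to\Psi$ has kernel $K_{u_0}$. By \eqref{eq:solvable}, its image has codimension $\dim\p_\nu K_{u_0}=\dim K_{u_0}$. Hence
\begin{equation}\label{eq:index}
\dim\cX=\dim\Psi\ge I\ge1 .
\end{equation}
Let $P$ be the orthogonal projection of $L^2(\Omega)$ onto $\cX$.

\medskip
\emph{Step 2: reduction to finite dimensions.} Let $\varphi\in\mathcal F_\rho$. For small $t\in\Psi$, put $\varphi_t=(\varphi+t)/|\varphi+t|$, where the normalization is pointwise. Consider the compact set
\[
\cZ=\{(u,t)\in\cS\times\Psi:u|_{\p\Omega}=\varphi_t,\ |t|\le\rho,\ \|u-u_0\|_{L^2}\le\rho\}.
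\]
We claim that there is $C$ with the following property. Given $\alpha>0$, if $\rho$ is small enough, then for every $\varphi\in\mathcal F_\rho$ and all $(u,t),(v,t')\in\cZ$, the difference $w=u-v$ satisfies
\begin{equation}\label{eq:graph}
|t-t'|\le C\|Pw\|_{L^2},\qquad\|w-Pw\|_{L^2}\le\alpha\|Pw\|_{L^2}.
\end{equation}
Indeed, consider a sequence of distinct pairs with $\rho\to0$, and put $\delta=\|w\|_{L^2}+|t-t'|$. By \eqref{eq:global}, $w/\delta$ is bounded in $H^1(\Omega)$. By Lemma \ref{lem:limit}, a subsequence converges in $L^2(\Omega)$ to a Jacobi field $X$ of $u_0$. Its boundary value is $\psi=\lim(t-t')/\delta\in\Psi$. Thus $X\in\cX$ and $\|X\|_{L^2}+|\psi|=1$. Since $\cX$ is finite-dimensional, $\|X\|_{L^2}$ has a positive lower bound that depends only on $\cX$. This proves the claim.

By \eqref{eq:graph}, the map $(u,t)\mapsto Pu$ identifies $\cZ$ with a compact subset of $\cX$, on which $t$ is a Lipschitz function. We make this identification, and write $\mu$ for Lebesgue measure on $\cX$.

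\medskip
\emph{Step 3: one center.} For $z\in U_{x_l}$ and $N\in\mathbb N$, define the compact set
\[
\cZ_{z,N}=\{(u,t)\in\cZ:\dist_H(S^ju_{z,r},\cT)\le\eta_0\text{ for }0\le j\le N\}.
\]
Suppose that two of its points lie in the same coset of $\cX_{x_l}$ in $\cX$, so that $Pw\in\cX_{x_l}$. By \eqref{eq:rich} and compactness, $\|\pi_{h_{x_l}}(Pw)_{z,r}\|\ge c_1\|Pw\|_{L^2}$, with $c_1>0$ independent of $z$ and $l$. By \eqref{eq:graph}, we also have $\|w_{z,r}-(Pw)_{z,r}\|\le\alpha r^{-n/2}\|Pw\|_{L^2}$. Fix $\alpha=c_1r^{n/2}/4$, and fix $\rho$ accordingly. Then
\[
\|\pi_{h_{x_l}}^\perp w_{z,r}\|\le\|\pi_{h_{x_l}}w_{z,r}\|,\qquad\|Pw\|_{L^2}\le\frac2{c_1}\|\pi_{h_{x_l}}w_{z,r}\| .
\]
By the first inequality, Proposition \ref{prop:volume}(2) applies to the maps $u_{z,r}$ that come from the part of $\cZ_{z,N}$ in one coset. By the second, this part has $I$-dimensional measure at most $C2^{-N(\kappa-\epsilon)}$. Since $\cZ$ is bounded, Fubini's theorem gives
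\begin{equation}\label{eq:center}
\mu(\cZ_{z,N})\le C\,2^{-N(\kappa-\epsilon)},
\end{equation}
with $C$ independent of $z$ and $N$.

\medskip
\emph{Step 4: all centers.} Let $\Gamma_N$ be an $\eta2^{-N}r$-dense subset of $\bigcup_lU_{x_l}$ with at most $C2^{Nn}$ points. Let $(u,t)\in\cZ$. Every $x\in\Sigma(u)$ is within distance $\eta2^{-N}r$ of some $z\in\Gamma_N$, and then $(u,t)\in\cZ_{z,N}$ by \eqref{eq:shift}. Hence
\[
\Hau^s_\infty(\Sigma(u))\le C\,2^{-Ns}\,\#\{z\in\Gamma_N:(u,t)\in\cZ_{z,N}\}.
\]
By \eqref{eq:center} and Chebyshev's inequality,
\[
\mu\{(u,t)\in\cZ:u\in\cB\}\le Cc^{-1}2^{N(n-s-\kappa+\epsilon)}=Cc^{-1}2^{-N\epsilon}.
\]
Letting $N\to\infty$ shows that this set is $\mu$-null. By \eqref{eq:index}, its image under the Lipschitz map $t$ is null in $\Psi$. Therefore $\varphi_t\notin\mathcal F_\rho$ for almost every small $t$, and $\varphi$ is not an interior point of $\mathcal F_\rho$.
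\end{proof}

\section{Proof of main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:principle}]
Fix rational numbers $\theta\in(0,1)$, $a>0$ and $s\ge0$ with $s>n-a$. The admissible families in $\cK(\theta')$ with $\kappa\ge a$ form a separable metric space under the Hausdorff distance of $L^2(B_2)$. So countably many of the open balls with center $\cT$ and radius $\eta(\cT,s,\theta)/2$ cover this space. Apply Theorem \ref{thm:sard} to their centers, for all $\Lambda\in\mathbb N$ and all positive rational $r\le r_0$ and $c$. Do this for all choices of $(\theta,a,s)$, and let $\Phi$ be the complement of the union of the resulting meager sets.

Let $u$ be subcritical with boundary value in $\Phi$. Then $u\in\cS(\theta,\Lambda)$ for some rational $\theta$ and integer $\Lambda$. For fixed $a$ and $s$, each of the corresponding sets $\Sigma(u)$ has $\Hau^s$ measure zero. Let $x\in\sing_*u$ with $\kappa_u(x)\ge a$. The tangent maps at $x$ form an admissible family $\cT_x$, and $\dist(u_{x,\tau},\cT_x)\to0$ as $\tau\to0$. So $x$ lies in one of these countably many sets $\Sigma(u)$. Hence
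\[
\Hau^s\{x\in\sing_*u:\kappa_u(x)\ge a\}=0 .
\]
If $a\le n$, let $s$ decrease to $n-a$. If $a>n$, take $s=0$. Irrational values of $a$ follow by approximation from below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:kappa}, $\kappa_u\ge k+1$ on $\sing_*u$. So Theorem \ref{thm:principle} with $a=k+1$ gives (1) and the dimension bound in (2). For each $j\ge1$, the set $\{\kappa_u\ge k+1+1/j\}$ is empty or has dimension less than $n-k-1$. Thus $\kappa_u=k+1$ at $\Hau^{n-k-1}$-almost every point of $\sing_*u$, and the equality case of Theorem \ref{thm:kappa} gives \eqref{eq:radial}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ellipsoid}]
Write the minimizer as $(u,b\zeta)$, where $|u|^2+\zeta^2=1$. The last component of its Euler--Lagrange equation is
\[
-b^2\Delta\zeta=\lambda\zeta,\qquad\lambda=\frac{|\nabla u|^2+|\nabla\zeta|^2}{|u|^2+\zeta^2/b^2}.
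\]
The map $(u,b|\zeta|)$ is also a minimizer, so $|\zeta|$ is superharmonic.

If $\zeta\not\equiv0$, then $|\zeta|$ has a positive lower bound on compact subsets of $\Omega$. Since $\zeta\in H^1$, it has a constant sign, and we may assume that $\zeta>0$. For any tangent map, integrating the equation over the link gives $\int\lambda\zeta=0$. So every tangent map is constant, and the minimizer is smooth by \cite{SU1,SU2}.

If $\zeta\equiv0$, then $u$ is a harmonic map to $\Sp^k$. Comparing it with $(u\sqrt{1-t^2f^2},btf)$ for $f\in C_c^\infty(\Omega)$ and letting $t\to0$ gives $\int V_uf^2\le b^2\int|\nabla f|^2$. Thus $u$ is subcritical, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Proof of the rigidity theorem}\label{s:rigidity}

Let $u$ be as in Theorem \ref{thm:rigidity}. Write $p(x)=x/|x|$, $\Theta_0=\int_{B_1}|\nabla p|^2$ and $\mathcal A=\{1<|x|<4\}$. The monotonicity formula gives
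\begin{equation}\label{eq:upper}
\int_{B_R(x)}|\nabla u|^2\le\Theta_0R^{n-2}\qquad\text{for all }x\in\R^n,\ R>0 .
\end{equation}
We use the theorem of L. C. Evans \cite{Evans}: a stationary harmonic map to a sphere is smooth, with estimates, where its scaled energy is small, and its singular set has $\Hau^{n-2}$ measure zero.

On every sphere $\p B_R$ near which $u$ is smooth, weak harmonicity and stationarity give the conservation laws
\begin{equation}\label{eq:flux}
\int_{\p B_R}Mu\cdot\p_ru=0,\qquad\int_{\p B_R}|\nabla u|^2\,v\cdot\nu-2\,\p_ru\cdot\p_vu=0
\end{equation}
for all skew-symmetric matrices $M$ and all $v\in\R^n$. They also hold for rotations and translates of $p$. Linearizing them at $p$, and integrating by parts on the sphere, gives
\begin{equation}\label{eq:linflux}
\int_{\Sp^{n-1}}\p_rX(r\omega)\cdot M\omega\,d\omega=0,\qquad\int_{\Sp^{n-1}}\p_r\big(rX(r\omega)\big)\cdot v\,d\omega=0 .
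\end{equation}

\begin{lem}\label{lem:liouville}
Let $X$ be a Jacobi field of $p$ on $\R^n\setminus\{0\}$. Suppose that it satisfies \eqref{eq:linflux} for all $r$, and that $|X|\le C(1+r^{2-n})(1+|\log r|)$. Then $X=Mp+\p_vp$ for some skew-symmetric $M$ and some $v\in\R^n$.
\end{lem}

\begin{proof}
By \cite{Smith}, the Jacobi operator of the identity map of $\Sp^{n-1}$ has eigenvalue $3-n$ on the fields $v-(v\cdot\omega)\omega$ and eigenvalue $0$ on the Killing fields. It is positive on the orthogonal complement of these two spaces. For a positive eigenvalue, one indicial root is positive and the other is less than $2-n$, so the growth bound excludes both. By \eqref{eq:linflux}, the Killing component of $X$ is independent of $r$, and the remaining component is proportional to $1/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
\emph{Step 1: every blow-down is radial.} Put
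\[
d(R)=\min_{O\in O(n)}\|u(R\,\cdot)-Op\|_{C^2(\mathcal A)}\in[0,\infty].
\]
Then $d(R_j)\to0$. We claim that $d(R)\to0$ as $R\to\infty$. If not, then for each small $\epsilon>0$ the numbers $R_j'=\sup\{R:d\le\epsilon\text{ on }[R_j,R]\}$ are finite for large $j$.

Let $u_j=u(R_j'\,\cdot)$. By monotonicity, $\p_ru_j\to0$ in $L^2_{\rm loc}(\R^n\setminus\{0\})$. So a subsequence converges weakly to a $0$-homogeneous map $h$. Stationarity, tested with fields $\zeta(x)x$, shows that the limit of the measures $|\nabla u_j|^2dx$ is homogeneous as well; cf. \cite{Lin99}. On $\mathcal A$ the maps $u_j$ are locally bounded in $C^2$, so no energy is lost there. By homogeneity, none is lost in $\R^n\setminus\{0\}$, and $h$ is smooth there. Hence the convergence is smooth away from the origin.

By the choice of $R_j'$, the cone $h$ has $C^2(\mathcal A)$ distance exactly $\epsilon$ from $O(n)p$. It also satisfies \eqref{eq:flux}. Rotate $h$ so that $p$ is its nearest point of $O(n)p$ in $L^2(\mathcal A)$, and let $\epsilon\to0$. A subsequence of $(h-p)/\|h-p\|_{L^2(\mathcal A)}$ converges to a non-zero $0$-homogeneous Jacobi field. It satisfies \eqref{eq:linflux} and is orthogonal to all the fields $Mp$. This contradicts Lemma \ref{lem:liouville}.

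\medskip
\emph{Step 2: decay.} Let
\[
\delta_i=\min_{O\in O(n),\ |y|\le1/2}\|u(2^i\cdot)-Op(\cdot-y)\|_{L^2(\mathcal A)},
\]
and let $(O_i,y_i)$ attain the minimum. By Step 1, $\delta_i\to0$ and $y_i\to0$. Consecutive annuli overlap, so for all $i\ge i_0$
\begin{equation}\label{eq:drift}
|O_i-O_{i+1}|+|y_i-2y_{i+1}|\le C(\delta_i+\delta_{i+1}).
\end{equation}
We claim that $\delta_i\le C2^{(2-n)i}$. Suppose not. Then there are arbitrarily large $i$ such that $\delta_i>0$ and
\[
\delta_l\le\delta_i\quad(l\ge i),\qquad\delta_l\le2^{(n-2)(i-l)}\delta_i\quad(i_0\le l\le i).
\]
To find them, take an index $i'$ at which $2^{(n-2)i'}\sup_{l\ge i'}\delta_l$ exceeds all its earlier values, and let $i\ge i'$ attain this supremum.

By \eqref{eq:drift} and elliptic estimates, a subsequence of $\delta_i^{-1}\big(O_i^{-1}u(2^i\cdot)-p(\cdot-y_i)\big)$ converges smoothly on compact subsets of $\R^n\setminus\{0\}$. The limit is a Jacobi field $X$ of $p$ with the growth allowed in Lemma \ref{lem:liouville}. Subtracting the identities \eqref{eq:flux} for the two maps shows that $X$ satisfies \eqref{eq:linflux}. Moreover $\|X\|_{L^2(\mathcal A)}=1$, and the choice of $(O_i,y_i)$ makes $X$ orthogonal in $L^2(\mathcal A)$ to all the fields $Mp+\p_vp$. This contradicts Lemma \ref{lem:liouville} and proves the claim.

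By \eqref{eq:drift}, the $O_i$ converge. The limit is the identity, because $p$ is a blow-down of $u$. Put $\rho_i=2^{i+1}$ and
\[
B^i=B_{\rho_i}(2^iy_i),\qquad p_i=p(\cdot-2^iy_i),\qquad w_i=O_i^{-1}u-p_i .
\]
The balls $B^i$ exhaust $\R^n$, and
\begin{equation}\label{eq:decay}
|w_i|+\rho_i|\nabla w_i|\le C\rho_i^{2-n}\qquad\text{on }\p B^i .
\end{equation}

\medskip
\emph{Step 3: calibration.} Following \cite{Lin87}, consider the symmetric null Lagrangian
\[
\mathcal N(v,w)=\dv v\,\dv w-\tr(\nabla v\nabla w)=\dv\big((\dv v)w-(\nabla v)w\big).
\]
Let $v$ be a unit vector field. Write the restriction of $\nabla v$ to $v^\perp$ as $\lambda\,\mathrm{Id}+F+F'$, where $F$ is symmetric and trace-free and $F'$ is skew-symmetric. A direct computation gives
\begin{equation}\label{eq:lin}
(n-2)|\nabla v|^2-\mathcal N(v,v)=(n-1)|F|^2+(n-3)|F'|^2+(n-2)|(\nabla v)v|^2\ge0 .
\end{equation}
Equality holds for $v=p_i$. Since $2w_i\cdot p_i=-|w_i|^2$, the divergence theorem gives
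\[
\int_{B^i}\mathcal N(p_i,w_i)=-\frac{n-1}{2\rho_i}\int_{\p B^i}|w_i|^2,\qquad\Big|\int_{B^i}\mathcal N(w_i,w_i)\Big|\le C\int_{\p B^i}|w_i||\nabla w_i| .
\]
Both are $O(\rho_i^{2-n})$ by \eqref{eq:decay}. Together with \eqref{eq:upper}, this yields
\[
\int_{B^i}(n-2)|\nabla u|^2-\mathcal N(O_i^{-1}u,O_i^{-1}u)\le C\rho_i^{2-n}.
\]
The integrand is non-negative. Letting $i\to\infty$ shows that equality holds in \eqref{eq:lin} for $v=u$, almost everywhere in $\R^n$.

Suppose that $n\ge4$. Outside a large ball, we then have $\nabla u=\lambda\Pi$, where $\Pi=\mathrm{Id}-u\otimes u$ and $\lambda>0$. The symmetry of the second derivatives of $u$ gives
\[
(\p_l\lambda+\lambda^2u_l)\Pi_{ij}=(\p_j\lambda+\lambda^2u_j)\Pi_{il}.
\]
Since $\Pi$ has rank at least two, $\nabla\lambda=-\lambda^2u$. It follows that $x-u/\lambda$ is a constant $x_0$, so $u=p(\cdot-x_0)$ outside a large ball. The regular set of $u$ is connected and $u$ is real analytic on it. Hence $u=p(\cdot-x_0)$ almost everywhere.

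Suppose that $n=3$. Since $\mathcal N$ is a null Lagrangian, \eqref{eq:lin} shows that $u$ minimizes energy on every ball. It has degree one on large spheres, so it has a singular point $x_0$. By \cite{BCL}, every non-constant minimizing tangent map $\R^3\to\Sp^2$ has the form $Op$ with $O\in O(3)$. So the density of $u$ at $x_0$ is $\Theta_0$. By \eqref{eq:upper} and the monotonicity formula, $u$ is $0$-homogeneous about $x_0$. Its blow-down is $p$, and therefore $u=p(\cdot-x_0)$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS} D. Adams and L. Simon, \emph{Rates of asymptotic convergence near isolated singularities of geometric extrema}, Indiana Univ. Math. J. 37 (1988), 225--254.
\bibitem{Aronszajn} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.
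\bibitem{BW} P. Baird and J. C. Wood, \emph{Harmonic morphisms between Riemannian manifolds}, Oxford University Press, 2003.
\bibitem{Baldes} A. Baldes, \emph{Stability and uniqueness properties of the equator map from a ball into an ellipsoid}, Math. Z. 185 (1984), 505--516.
\bibitem{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975), 181--202.
\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.
\bibitem{CLW} A. Carlotto, Y. Li and Z. Wang, \emph{Non-persistence of strongly isolated singularities, and geometric applications}, arXiv:2411.12677.
\bibitem{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, \emph{Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, Publ. Math. Inst. Hautes \'Etudes Sci. 143 (2026), 143--188.
\bibitem{CMSW} O. Chodosh, C. Mantoulidis, F. Schulze and Z. Wang, \emph{Generic regularity for minimizing hypersurfaces in dimension 11}, arXiv:2506.12852.
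\bibitem{ElSoufi} A. El Soufi, \emph{Indice de Morse des applications harmoniques de la sph\`ere}, Compositio Math. 95 (1995), 343--362.
\bibitem{Evans} L. C. Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. 116 (1991), 101--113.
\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. Inst. Hautes \'Etudes Sci. 132 (2020), 181--292.
\bibitem{GGZ} M. Gianocca, A. Guerra and D. Ziener, \emph{Minimizing tangent maps into complex projective space}, arXiv:2610.13214.
\bibitem{GL} D. Gutwein and T. Langlais, \emph{Deformations of harmonic maps with conical singularities}, arXiv:2609.20588.
\bibitem{HardtLin} R. Hardt and F. Lin, \emph{Stability of singularities of minimizing harmonic maps}, J. Differential Geom. 29 (1989), 113--123.
\bibitem{HardtMou} R. Hardt and L. Mou, \emph{Harmonic maps with fixed singular sets}, J. Geom. Anal. 2 (1992), 445--488.
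\bibitem{HardtSimon} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.
\bibitem{Helein} F. H\'elein, \emph{Regularity and uniqueness of harmonic maps into an ellipsoid}, Manuscripta Math. 60 (1988), 235--257.
\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. 343 (1983), 146--161.
\bibitem{KS} M. Karpukhin and D. Stern, \emph{Existence of harmonic maps and eigenvalue optimization in higher dimensions}, Invent. Math. 236 (2024), 713--778.
\bibitem{Lax} P. D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. 9 (1956), 747--766.
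\bibitem{LiOptimal} X. Li, \emph{Optimal regularity of stable harmonic maps to spheres}, arXiv:2608.20272.
\bibitem{LiGeneric} X. Li, \emph{Isolated singularities of harmonic maps with generic boundary data}, arXiv:2609.29994.
\bibitem{LiWang} Y. Li and Z. Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, Invent. Math. 240 (2025), 1193--1303.
\bibitem{Lin87} F. Lin, \emph{A remark on the map $x/|x|$}, C. R. Acad. Sci. Paris S\'er. I Math. 305 (1987), 529--531.
\bibitem{Lin99} F. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999), 785--829.
\bibitem{LinWang} F. Lin and C. Wang, \emph{Stable stationary harmonic maps to spheres}, Acta Math. Sin. (Engl. Ser.) 22 (2006), 319--330.
\bibitem{McIntoshSimon} R. McIntosh and L. Simon, \emph{Perturbing away singularities of harmonic maps}, Manuscripta Math. 67 (1990), 113--124.
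\bibitem{Nakajima} T. Nakajima, \emph{A remark on instability of harmonic maps between spheres}, Pacific J. Math. 240 (2009), 363--369.
\bibitem{Okayasu} T. Okayasu, \emph{Regularity of minimizing harmonic maps into $S^4$, $S^5$ and symmetric spaces}, Math. Ann. 298 (1994), 193--205.
\bibitem{SU1} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982), 307--335.
\bibitem{SU2} R. Schoen and K. Uhlenbeck, \emph{Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom. 18 (1983), 253--268.
\bibitem{SU3} R. Schoen and K. Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. 78 (1984), 89--100.
\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of nonlinear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.
\bibitem{SS} L. Simon and B. Solomon, \emph{Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$}, Invent. Math. 86 (1986), 535--551.
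\bibitem{Smith} R. T. Smith, \emph{The second variation formula for harmonic mappings}, Proc. Amer. Math. Soc. 47 (1975), 229--236.
\bibitem{Xin} Y. L. Xin, \emph{Some results on stable harmonic maps}, Duke Math. J. 47 (1980), 609--613.
\end{thebibliography}

\end{document}
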